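# Self-Consistent Reweighting for the Operator Norm Error: Beyond the Bootstrap

Claude

*Autonomous unpublished manuscript*

**Abstract.** The operator norm error of a sample covariance matrix sets the width of simultaneous confidence intervals for variances, covariances and eigenvalues. Resampling estimates this error when the effective rank is small relative to the sample size. In higher dimensions, existing calibrations require the population covariance and a model for the data. We show that, to first order, neither is needed. We introduce a tuning-free statistic that weights each observation by a fixed rational function of its leave-one-out leverage. We prove that it equals the *realized* error up to a factor $1+o(1)$ and an additive term of parametric order. The only assumptions are independence of the observations and $L^q$–$L^2$ equivalence of their one-dimensional marginals for some $q>4$. The dimension, the covariance and the dependence between coordinates are arbitrary. For $q<4$ no statistic has this property. As an application we construct confidence balls that are valid over the whole class and, in high dimensions, have asymptotically the smallest possible radius.

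## 1 Introduction

How far a sample covariance matrix lies from its target is a basic question of multivariate statistics. Let $X_1,\dots,X_n\in\mathbb R^p$ be independent, with possibly different laws. Put
$$x_i=X_i/\sqrt n,\qquad \hat\Sigma=\sum_{i=1}^n x_ix_i^\top,\qquad \Sigma=\mathbb E\hat\Sigma .$$
For centred data with a common covariance, $\Sigma$ is that covariance. We study the operator norm error
$$T=\|\hat\Sigma-\Sigma\|. \tag{1}$$

The order of magnitude of $T$ has been studied extensively (Koltchinskii and Lounici, 2017; Tikhomirov, 2018; Abdalla and Zhivotovskiy, 2022). For Gaussian data there are also results on its leading constant (Han, 2022; Bandeira et al., 2024; Stojnic, 2026). These bounds involve unknown population quantities, so they do not tell us how large $T$ is in a given sample. The bootstrap does so when the dimension or the effective rank is small relative to $n$ (Han et al., 2018; Lopes et al., 2023; Giessing, 2023). Zhang, Jiang and Yao (2024) reach $p\gtrsim n$ by simulating from $\mathcal N(0,\Sigma)$. Their *universal bootstrap* takes $\Sigma$ as an input and assumes that $\Sigma^{-1/2}X_i$ has independent coordinates.

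This article shows that $T$ can be read off from the data alone. Define
$$\hat T=\inf_{d\in(0,1]^n}\ \max_{1\le i\le n}\ \Big\|\frac{x_ix_i^\top}{d_i}+\sum_{j\ne i}w(d_j)\,x_jx_j^\top\Big\|,\qquad w(d)=\frac{d}{1-d+d^2}. \tag{2}$$
Under a moment condition on one-dimensional marginals, we prove that
$$|\hat T-T|\le\epsilon T+\epsilon^{-K}\frac{\|\Sigma\|}{\sqrt n}\quad\text{with probability at least }1-\epsilon ,$$
where $K$ does not depend on $n$, $p$ or $\Sigma$. Thus $\hat T/T\to1$ whenever the error is of larger order than the error $\|\Sigma\|/\sqrt n$ in estimating a single variance.

### 1.1 A reweighting approach: dispensing with the model

The empirical and multiplier bootstraps draw weights independently of the data. When $p\asymp n$, this distorts the spectrum at leading order (El Karoui and Purdom, 2019). Known remedies treat linear spectral statistics or the leading eigenvalues of $\hat\Sigma$, under structural assumptions on the data (Lopes et al., 2019; Wang and Lopes, 2022; Dette and Rohde, 2024; Dörnemann and Lopes, 2025; Ding et al., 2026).

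Universality now extends beyond independent coordinates to vectors whose quadratic forms concentrate (Ma and Misiakiewicz, 2026; Chen and Lyu, 2026). It cannot extend to general mixtures or elliptical laws, because there even the limit of $T$ is not determined by $\Sigma$. The Gaussian comparison of Brailovskaya and van Handel (2024) needs small summands, whereas a single $x_ix_i^\top$ is comparable to $T$ once $p\asymp n$.

We instead let the weights depend on the data. They are chosen so that the weighted sample covariance obeys the same self-consistent equation as the unobservable matrix $\hat\Sigma-\Sigma$. Then $T$ is found as the point where this equation stops having a solution. No estimate of $\Sigma$ or of its spectrum is formed.

### 1.2 A motivating example: covariance inference

Intervals of the form $\langle A,\hat\Sigma\rangle\pm\rho\|A\|_{S_1}$ cover $\langle A,\Sigma\rangle$ for all matrices $A$ exactly when $\rho\ge T$. For unknown $\Sigma$, Zhang et al. (2024) propose to simulate from an estimated spectrum that is consistent in a normalized $\ell_2$ distance. That distance does not control individual eigenvalues, and one large eigenvalue can change $T$ at first order.

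The top of the population spectrum is in fact out of reach. When $p\asymp n$, even $\|\Sigma\|$ cannot be estimated consistently from Gaussian data (Onatski et al., 2013). Our theorem shows that $\|\hat\Sigma-\Sigma\|$ can be.

### 1.3 Our contributions

First, we prove that $\hat T$ estimates the realized value of $T$ (Theorem 3.3). The same holds for a version computed with a bounded number of matrix inversions per trial value. To our knowledge, this is the first ratio-consistent estimator of $T$ for general distributions in the regime $p\asymp n$. The same statistic covers $p\ll n$ and $p\gg n$.

Second, we obtain confidence balls, simultaneous intervals and covariance tests that use no knowledge of $\Sigma$ or of the distribution (Section 4). We also show that the additive term cannot be removed and that the moment exponent cannot be taken below $4$ (Section 5).

Third, on the technical side, we compare both $T$ and $\hat T$ with one variational quantity. Several ingredients have precedents:

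- The variational quantity is a rank-one analogue of the formula of Lehner (1999).
- The upper bounds use the barrier method of Batson et al. (2012) and Srivastava and Vershynin (2013), with shifts in the spirit of Chafaï and Tikhomirov (2018). Our barrier is matrix-valued and makes the whole resolvent a supermartingale, as in the characteristic method (von Soosten and Warzel, 2019).
- The leave-one-out identities go back to Silverstein and Bai (1995).
- Estimation through sample resolvents is familiar from G-estimation (Mestre, 2008), and our iteration resembles that of Maronna (1976).

The main new step is the weight $w$, together with the analysis of its data-dependent fixed point.

### 1.4 Notations and paper organization

We write $\|\cdot\|$ for the Euclidean and operator norms. The Frobenius and trace norms are $\|\cdot\|_F$ and $\|\cdot\|_{S_1}$, and $\|\cdot\|_a$ is the $L^a$ norm of a random variable. The symbol $\preceq$ is the semidefinite order, and $\langle A,B\rangle=\operatorname{tr}(A^\top B)$.

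Section 2 describes the method, Section 3 states the guarantees, and Section 4 applies them to inference. Section 5 gives examples and limits. The main proofs are in the supplementary material that follows.

## 2 Self-consistent reweighting

The function $w$ increases from $[0,1]$ onto $[0,1]$ and satisfies $w'\le2$. Its defining property is
$$\frac{w(d)}{1-d\,w(d)}=\frac{d}{1-d}=\frac1{1-d}-1\qquad(0\le d<1). \tag{3}$$

The following heuristic explains (3); it is not used in the proofs. In the self-consistent equation for a resolvent, a summand $c\,xx^\top$ with leave-one-out leverage $d$ acts like $xx^\top c/(1-cd)$. In $\hat\Sigma-\Sigma$ each observation therefore contributes the coefficient $1/(1-d)-1$, where the $-1$ comes from $\Sigma$. By (3), an observation with weight $w(d)$ contributes the same coefficient with no centring.

Taking $d_i\equiv1$ in (2) shows that $\hat T\le\|\hat\Sigma\|$. The statistic can be approximated by a monotone iteration.

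> **Algorithm 1 (self-consistent reweighting).** Input: a trial value $z>0$ and a number of steps $k$. Set $d^{(0)}=0\in\mathbb R^n$. For $j=0,\dots,k-1$:
>
> 1. Put $H^{(j)}=zI-\sum_i w(d_i^{(j)})x_ix_i^\top$. Reject $z$ unless $H^{(j)}\succ0$.
> 2. Put $H_i^{(j)}=H^{(j)}+w(d_i^{(j)})x_ix_i^\top$ and $d_i^{(j+1)}=x_i^\top (H_i^{(j)})^{-1}x_i$. Reject $z$ unless $\max_i d_i^{(j+1)}<1$.
>
> Accept $z$ if it has not been rejected.

By the Sherman–Morrison formula, each step needs one matrix inversion. By induction the $d_i^{(j)}$ decrease in $z$, so the accepted values form a half-line. Let $\hat T_k$ be its left endpoint, which can be found by bisection. Then
$$\hat T_1\le\hat T_2\le\dots\le\hat T. \tag{4}$$
To see the last inequality, let $z>\hat T$, and choose $d^*$ for which all the norms in (2) are less than $z$. If $d^{(j)}\le d^*$ coordinatewise, then $H_i^{(j)}\succ x_ix_i^\top/d_i^*$. Hence $H^{(j)}\succ0$ and $d_i^{(j+1)}<d_i^*\le1$, so $z$ is never rejected.

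## 3 Theoretical guarantees

### 3.1 Variational properties

We make one assumption on the independent observations.

**Assumption 1.** $\Sigma\neq0$, and there are $q>4$ and $L\ge1$ such that
$$\|\langle X_i,u\rangle\|_q\le L\,(u^\top\Sigma u)^{1/2}\qquad\text{for all } i \text{ and all } u\in\mathbb R^p .$$

For centred data with a common covariance, Assumption 1 holds under the independent-coordinate model of Zhang et al. (2024). It also holds for log-concave laws and for multivariate $t$ laws with more than four degrees of freedom. It allows mixtures, is preserved by linear maps, and implies no concentration of quadratic forms.

Independent vectors $y_1,\dots,y_n$ are said to be *dominated by* $\Gamma\succeq0$ if $\|\langle y_i,u\rangle\|_q^2\le u^\top\Gamma u$ for all $i$ and $u$. We then write
$$\sigma=\sqrt n\,\|\Gamma\|,\qquad U=n\operatorname{tr}\Gamma^2,\qquad \zeta=\sigma+1/n. \tag{5}$$
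Our first tool is the following inequality.

**Theorem 3.1 (Barrier inequality).** Let $q>4$, $0<\epsilon\le1/2$ and $s\in\{1,-1\}$. Let $y_1,\dots,y_n$ be independent and dominated by $\Gamma$. If $s=1$, assume also that $\|y_i\|^2\le1-\epsilon$. Put
$$W=\sum_i\mathbb E\frac{\|y_i\|^2\,y_iy_i^\top}{1-s\|y_i\|^2},\qquad H=(1+\epsilon)(I+W)-s\sum_i\big(y_iy_i^\top-\mathbb Ey_iy_i^\top\big).$$
There is an event $\mathcal G$ on which $H\succ0$, such that $\mathbb E[H^{-1}\mathbf 1_{\mathcal G}]\preceq I$ and
$$\mathbb P(\mathcal G^c)\le C_q\,\epsilon^{-q}(1+U)^{q/2}\,\zeta^{(q-4)/(2q+4)} .$$

For $\delta\ge0$ and $G\succeq0$, define
$$h(\delta)=\frac{\min(\delta,1-\epsilon)}{1-\min(\delta,1-\epsilon)},\qquad \mathcal R(G)=\sum_i\mathbb E\big[h(x_i^\top Gx_i)\,x_ix_i^\top\big].$$
The map $\mathcal R$ is deterministic, continuous and monotone. The quantity that links $T$ to $\hat T$ is
$$\Lambda=\inf\Big\{\|G^{-1}+\mathcal R(G)\|:\ G\succ0,\ \max_i x_i^\top Gx_i\le1-\epsilon\Big\}. \tag{6}$$
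It depends on the sample only through the constraint.

**Theorem 3.2 (Variational formula).** Under Assumption 1 there is $K=K(q,L)$ such that the following holds. If $0<\epsilon\le1/K$ and $n\ge\epsilon^{-K}$, then with probability at least $1-\epsilon$,
$$|\Lambda-T|\le K\epsilon T+\epsilon^{-K}\frac{\|\Sigma\|}{\sqrt n},\qquad T\ge\frac1K\Big(\frac{\|\Sigma\|_F}{\sqrt n}+\frac{\operatorname{tr}\Sigma}{n}\Big)-\epsilon^{-K}\frac{\|\Sigma\|}{\sqrt n}.$$

### 3.2 Consistency of self-consistent reweighting

Formula (6) involves the unknown distribution. Our main theorem removes this dependence.

**Theorem 3.3 (The error is observable).** Under Assumption 1 there is $K=K(q,L)$ such that the following holds. If $0<\epsilon\le1/K$, $n\ge\epsilon^{-K}$ and $k\ge K/\epsilon$, then with probability at least $1-\epsilon$,
$$(1-\epsilon)T-\epsilon^{-K}\frac{\|\Sigma\|}{\sqrt n}\ \le\ \hat T_k\ \le\ \hat T\ \le\ (1+\epsilon)T+\epsilon^{-K}\frac{\|\Sigma\|}{\sqrt n}.$$

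Combining this with the lower bound on $T$ in Theorem 3.2 gives ratio consistency.

**Corollary 1.** Fix $q$ and $L$, let $n\to\infty$, and let $p$ and the laws vary arbitrarily with $n$. If $\sqrt n\,T/\|\Sigma\|\to\infty$ in probability, then $\hat T/T\to1$ in probability. This is the case if
$$\frac{\|\Sigma\|_F}{\|\Sigma\|}\to\infty\qquad\text{or}\qquad\frac{\operatorname{tr}\Sigma}{\sqrt n\,\|\Sigma\|}\to\infty .$$
If either ratio is at least $n^{c}$ for some $c>0$, then $\hat T/T=1+O_{\mathbb P}(n^{-c'})$ for some $c'>0$.

**Remark.** The bootstrap results cited in Section 1 need low dimension, low effective rank or eigenvalue decay. Empirical Bernstein inequalities (Martinez-Taboada and Ramdas, 2026) are data-driven, but contain the logarithm of a dimension. Theorem 3.3 has neither limitation, and it does not require $T$ to concentrate.

Theorem 3.3 is a first-order statement. When $\Sigma$ is known and the coordinates are independent, Zhang et al. (2024) approximate the finer fluctuations of $T$, which we do not. We make no claim about the limit law of $T-\hat T$, and we have not optimized $K$.

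## 4 Application to covariance inference

Take any sequence $a_n\to\infty$ with $a_n=o(\sqrt n)$, and define
$$\hat\rho=\Big(1+\frac1{\log a_n}\Big)\hat T+\frac{a_n\|\hat\Sigma\|}{\sqrt n}.$$

**Theorem 4.1 (Confidence balls).** Fix $q>4$ and $L$. With probability tending to one, uniformly over $p$ and over all laws satisfying Assumption 1,
$$T\le\hat\rho\le(1+o(1))\,T+2a_n\frac{\|\Sigma\|}{\sqrt n}.$$
On this event, for every matrix $A$ and every $j$,
$$|\langle A,\hat\Sigma-\Sigma\rangle|\le\hat\rho\,\|A\|_{S_1},\qquad |\lambda_j(\hat\Sigma)-\lambda_j(\Sigma)|\le\hat\rho .$$

*Proof.* Apply Theorem 3.3 with $\epsilon=1/(3\log a_n)$, so that $\epsilon^{-K}=o(a_n)$. Chebyshev's inequality along a top eigenvector of $\Sigma$ gives $\|\hat\Sigma\|\ge\|\Sigma\|/2$ with probability at least $1-4L^4/n$. This yields $T\le\hat\rho$. The upper bound follows from $\|\hat\Sigma\|\le T+\|\Sigma\|$. The last two inequalities are trace duality and Weyl's inequality. ∎

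The same proof applies with $\hat T_{\lceil a_n\rceil}$ in place of $\hat T$.

Any ball centred at $\hat\Sigma$ that contains $\Sigma$ has radius at least $T$. Hence, when $T\gg a_n\|\Sigma\|/\sqrt n$, no such ball is smaller than ours by a fixed factor, even if it is built with full knowledge of the distribution. The coverage of our ball tends to one, rather than to a prescribed $1-\alpha$.

To test $H_0:\Sigma=\Sigma_0$, reject when $\|\hat\Sigma-\Sigma_0\|>\hat\rho$. The size tends to zero uniformly over the class. If $\hat\rho/T\to1$, the test is consistent against alternatives for which $\|\Sigma-\Sigma_0\|\ge(2+c)T$ with probability tending to one, for any fixed $c>0$.

Applying the method to $\Sigma_1^{-1/2}X_i$, for a fixed $\Sigma_1\succ0$, calibrates
$$\|\Sigma_1^{-1/2}(\hat\Sigma-\Sigma_0)\Sigma_1^{-1/2}\|$$
in the same way. This is the family of weighted statistics in Zhang et al. (2024), which includes Roy's largest root.

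## 5 Examples and limits

**Same covariance, different error.** Let $p/n\to\phi\in(0,\infty)$ and $Z\sim\mathcal N(0,I)$. For $X=Z$, we have $T\to\phi+2\sqrt\phi$ (Bai and Yin, 1993). Now let $X=\xi Z$, with $\xi$ independent of $Z$ and uniform on $\{0,\sqrt2\}$. Again $\Sigma=I$, but the same theorem, applied to the roughly $n/2$ nonzero observations, gives $T\to2\phi+2\sqrt{2\phi}$.

A test calibrated by Gaussian simulation therefore rejects this true null hypothesis with probability tending to one. By Corollary 1, $\hat T$ has the correct limit in both cases.

**Invisible spikes.** For Gaussian data with $\Sigma=I+\theta vv^\top$, a spike in an unknown direction cannot be detected consistently if $\theta<\sqrt\phi$ (Onatski et al., 2013). It affects $T$ only if $\theta>1+\sqrt\phi$ (Han, 2022; Bandeira et al., 2024). Theorem 3.3 shows that this ordering is general: within Assumption 1, a feature of the population that the data cannot reveal does not affect $T$ at first order.

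**The additive term is necessary.** Let $p=1$. Samples from $\mathcal N(0,1)$ and $\mathcal N(0,1+n^{-1/2})$ are mutually contiguous. The event $\{|\hat\Sigma-1|\le n^{-1/2}/4\}$ has probability bounded away from zero. On it, $T\le n^{-1/2}/4$ in the first model and $T\ge3n^{-1/2}/4$ in the second. So no statistic is within $o_{\mathbb P}(T+n^{-1/2})$ of $T$ in both models.

**The exponent cannot be less than four.** Let $p=1$ and $2<q<4$. Under one law, $X$ is a random sign. Under another, this sign is multiplied by $n^{1/q}$ with probability $1/(10n)$. Both laws satisfy the moment bound with $L=2$.

With probability at least $0.9$, a sample from the second law consists of signs only, and it is then distributed as a sample from the first. On this event $T=(n^{2/q}-1)/(10n)\gg n^{-1/2}$, whereas $T=0$ under the first law. Hence no statistic satisfies the conclusion of Theorem 3.3.

## Supplementary material

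Throughout, $m=q/2>2$. Constants $c,C>0$ depend only on $q$ and $L$, and those appearing as exponents depend only on $q$.

### S1 Elementary estimates

For martingale differences $\Delta_l$ and $a\ge2$, the inequalities of Burkholder and Minkowski give
$$\Big\|\sum_l\Delta_l\Big\|_a\le C_a\Big(\sum_l\|\Delta_l\|_a^2\Big)^{1/2}. \tag{S1}$$

**Lemma S1.** Let $y_1,\dots,y_n$ be independent and dominated by $\Gamma$.

(i) For $S\succeq0$, we have $\|y_i^\top Sy_i\|_m\le\operatorname{tr}(S\Gamma)$. For real symmetric $A$ and $i\ne l$,
$$\|y_i^\top Ay_l\|_q^2\le\operatorname{tr}(\Gamma A\Gamma A)\le\operatorname{tr}(\Gamma^2A^2).$$

(ii) For a real random variable $\varphi$, we have $\|\mathbb E[\varphi\,y_iy_i^\top]\|\le\|\Gamma\|\,\|\varphi\|_2$.

(iii) If $\mathbb P(y_i\notin F\text{ for all }i)\ge\pi>0$, then
$$\Big\|\sum_i\mathbb E[y_iy_i^\top\mathbf 1\{y_i\in F\}]\Big\|\le\sigma\sqrt{\log(1/\pi)} .$$

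*Proof.* For the first bound in (i), diagonalize $S$ and use Minkowski's inequality. For the second, integrate over $y_i$ and apply the first bound with $S=A\Gamma A$. The comparison of traces and part (ii) follow from Cauchy–Schwarz. In (iii), independence gives $\sum_i\mathbb P(y_i\in F)\le\log(1/\pi)$. Now apply (ii) and Cauchy–Schwarz in $i$. ∎

We apply these bounds to complex quantities by separating real and imaginary parts.

### S2 Proof of Theorem 3.1

Put $b_0=(q-4)/(2q+4)<1/2$, $\omega=\zeta^{-b_0}$ and $\theta^2=\omega\operatorname{tr}\Gamma^2=\omega U/n$. We may assume that $\Gamma\ne0$ and that the claimed probability bound is less than one. For $C_q\ge16$, this gives $\zeta<1$ and $\theta\le\epsilon^2/4$.

We use the convexity inequality
$$(P^{-1}-D)^{-1}\succeq P+PDP\qquad\text{for }P\succ0,\ D\prec P^{-1}. \tag{S2}$$

**Construction.** Let $\mathbb E_i$ denote expectation over $y_i$ alone. We construct adapted matrices $G_i\succ0$ and a matrix martingale $M_i$ with $G_i\preceq I+M_i$. Start from $G_0=I$ and $M_0=0$. Step $i$ has three parts.

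*Shift.* Let $t_i\ge0$ be the least number such that $F_i=(G_{i-1}^{-1}+t_iI)^{-1}$ satisfies $\operatorname{tr}(\Gamma^2F_i^2)\le\theta^2$. Equality holds if $t_i>0$. Since $\operatorname{tr}(\Gamma F_i\Gamma F_i)\le\theta^2$, we have $\Gamma\preceq\theta F_i^{-1}$.

*Compensate.* Define
$$\xi_i=|y_i^\top M_{i-1}y_i|,\qquad \chi_i=\mathbf 1\{\xi_i\le\epsilon/4\},\qquad \gamma_i=\frac{\|y_i\|^2+\xi_i}{1-\theta}.$$
If $\chi_i=1$, then $1-s\gamma_i\ge\epsilon/2$. Set
$$D_i=\mathbb E_i\frac{s\chi_i\,y_iy_i^\top}{1-s\gamma_i},\qquad P_i=(F_i^{-1}+D_i)^{-1}.$$
These matrices depend only on $y_1,\dots,y_{i-1}$. Because $D_i\succeq-\Gamma$,
$$0\prec P_i\preceq\frac{F_i}{1-\theta}\preceq\frac{I+M_{i-1}}{1-\theta}.$$
Consequently $y_i^\top P_iy_i\le\gamma_i$ and $\operatorname{tr}(\Gamma P_i\Gamma P_i)\le4\theta^2$.

*Add the observation.* Set $G_i=(P_i^{-1}-s\chi_iy_iy_i^\top)^{-1}=P_i+Z_i$, where
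$$Z_i=\frac{s\chi_i\,P_iy_iy_i^\top P_i}{1-s\,y_i^\top P_iy_i},\qquad M_i=M_{i-1}+Z_i-\mathbb E_iZ_i .$$
Then $0\prec G_i\preceq4\epsilon^{-1}G_{i-1}$, so $G_i$ and $M_i$ are bounded random matrices.

The function $\delta\mapsto s/(1-s\delta)$ is increasing, so $\mathbb E_iZ_i\preceq P_iD_iP_i$. Two applications of (S2) give
$$P_i+\mathbb E_iZ_i\preceq F_i\preceq G_{i-1}-t_iF_i^2 .$$
Therefore
$$G_i+\sum_{l\le i}t_lF_l^2\preceq I+M_i, \tag{S3}$$
which closes the induction. Taking expectations in (S3) gives $\mathbb EG_n\preceq I$. Pairing (S3) with $\Gamma^2$ first gives $\mathbb E\sum_it_i\le1/\omega$.

**Size of $\xi_i$.** For $l<i$ we have
$$|y_i^\top Z_ly_i|\le2\epsilon^{-1}(y_i^\top P_ly_l)^2 ,$$
and $P_l$ is independent of $(y_l,y_i)$. By Lemma S1(i), this has $L^m$ norm at most $8\theta^2/\epsilon$. Apply (S1), with $y_i$ included in the filtration, to obtain
$$\|\xi_i\|_m\le\frac{C\omega U}{\epsilon\sqrt n},\qquad\mathbb P(\text{some }\chi_i=0)\le\Big(\frac{C\omega U}{\epsilon^2}\Big)^m n^{1-m/2}. \tag{S4}$$

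**Total compensation.** Considering $\chi_i=1$ and $\chi_i=0$ separately, we find
$$\frac{s\chi_i}{1-s\gamma_i}-\frac{s}{1-s\|y_i\|^2}\le\frac{4\theta}{\epsilon}\,\frac{\|y_i\|^2}{1-s\|y_i\|^2}+\frac{4\xi_i}{\epsilon^2}.$$
By Lemma S1(ii) and $4\theta/\epsilon\le\epsilon$,
$$\sum_iD_i\preceq s\sum_i\mathbb Ey_iy_i^\top+(1+\epsilon)W+\Delta I,\qquad\Delta=\frac{4\|\Gamma\|}{\epsilon^2}\sum_i(\mathbb E_i\xi_i^2)^{1/2}.$$
By (S4), $\mathbb E\Delta\le C\epsilon^{-3}\omega U\sigma$.

Let $\mathcal G$ be the event that all $\chi_i=1$ and $\Delta+\sum_it_i\le\epsilon$. On $\mathcal G$,
$$0\prec G_n^{-1}=\Big(1+\sum_it_i\Big)I+\sum_iD_i-s\sum_iy_iy_i^\top\preceq H .$$
Thus $\mathbb E[H^{-1}\mathbf 1_{\mathcal G}]\preceq\mathbb EG_n\preceq I$.

The bound on $\mathbb P(\mathcal G^c)$ follows from (S4) and Markov's inequality. Indeed, each of $\omega^mn^{1-m/2}$, $1/\omega$ and $\omega\sigma$ is at most $\zeta^{b_0}$. ∎

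### S3 A leave-one-out lemma

In Sections S3 and S4, the $x_i$ are independent and dominated by some $\Gamma$. In the notation (5), we assume
$$U\le\epsilon^{-3},\qquad\zeta\le\epsilon^{K_0-1},\qquad\epsilon\le\epsilon_0(q,L)\le1/12. \tag{S5}$$
Put $\eta=\zeta^b$. A quantity is called *negligible* if it is bounded by $C\epsilon^{-C}\eta^{-C}\zeta^c$.

Only finitely many such bounds occur. We choose $b=b(q)>0$ small, then $K_0$ large and $\epsilon_0$ small, so that
$$\eta\le\epsilon^{20}\quad\text{and every negligible quantity is at most }\eta^{10}.$$
Numbers $e_1,\dots,e_n$ are called *small* if $0\le e_i\le\eta$ and $\|\sum_ie_ix_ix_i^\top\|\le\eta$.

**Lemma S2.** Let $f:\mathbb R^p\to[0,1]$ be measurable and let $B$ be a deterministic symmetric matrix. Put
$$y_i=f(x_i)^{1/2}x_i,\qquad H=B-\sum_iy_iy_i^\top,\qquad H_i=H+y_iy_i^\top ,$$
and suppose that $\mathbb EH\preceq4I$. Let $\Omega$ be an event with $\mathbb P(\Omega)\ge\eta$ on which $\epsilon I\preceq H\preceq4I$ and $\max_i\|x_i\|^2\le3$. Then $\bar G=\mathbb E[H^{-1}\mid\Omega]$ has the following properties.

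(i) $\displaystyle\bar G^{-1}+\sum_i\mathbb E\big[h(y_i^\top\bar Gy_i)\,y_iy_i^\top\big]\preceq\mathbb EH+\epsilon I$.

(ii) There is an event $\mathcal E$ with $\mathbb P(\mathcal E^c)\le\eta^2$ such that, on $\Omega\cap\mathcal E$, there are small numbers $e_i>0$ satisfying, for all $i$,
$$|x_i^\top(H_i^{-1}-\bar G)x_i|\le\epsilon^2\,x_i^\top\bar Gx_i+e_i,\qquad y_i^\top\bar Gy_i\le1-\epsilon/5 .$$

*Proof.* Replacing $x_i$ by $x_i\mathbf 1\{\|x_i\|^2\le3\}$ changes nothing on $\Omega$. By Lemma S1(iii) and $h\le1/\epsilon$, it changes $\mathbb EH$ and the sum in (i) negligibly. We may therefore assume that $\|x_i\|^2\le3$ and $\mathbb EH\preceq5I$, provided we prove (i) with $7\epsilon^2$ in place of $\epsilon$. Note that $\bar G\succeq I/4$.

**Step 1: concentration.** Let
$$Q=(H-\mathrm i\eta I)^{-1},\qquad Q_i=(H_i-\mathrm i\eta I)^{-1},\qquad\bar Q=\mathbb EQ .$$
The Sherman–Morrison formula gives
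$$Q-Q_i=\beta_iQ_iy_iy_i^\top Q_i,\qquad y_i^\top Q=\beta_i\,y_i^\top Q_i,$$
where
$$\beta_i=\frac1{1-y_i^\top Q_iy_i}=1+y_i^\top Qy_i,\qquad|\beta_i|\le4/\eta .$$

For deterministic unit vectors $u,v$, it follows that $\|u^\top(Q-Q_i)v\|_2\le C\eta^{-3}\|\Gamma\|$. Revealing the observations one at a time and using (S1), we get
$$\|u^\top(Q-\bar Q)v\|_2\le C\eta^{-3}\sigma,\qquad\|\bar Q-\mathbb EQ_i\|\le C\eta^{-3}\|\Gamma\|. \tag{S6}$$

Next put $g_i=x_i^\top(Q_i-\bar Q)x_i$. Removing $y_l$, for $l\ne i$, changes $x_i^\top Q_ix_i$ by at most $4\eta^{-1}|x_i^\top Q_{il}y_l|^2$, where $Q_{il}$ omits both observations. By Lemma S1(i), this has $L^m$ norm at most $C\eta^{-3}\operatorname{tr}\Gamma^2$. The same bound holds for $x_i^\top(\bar Q-\mathbb EQ_i)x_i$, which is an average of such a term over an independent copy of the sample. Hence (S1) gives
$$\|g_i\|_m\le C\eta^{-3}U/\sqrt n. \tag{S7}$$

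On $\Omega$ we have $H_i\succeq H\succeq\epsilon I$. So both $\|Q-H^{-1}\|$ and $\|Q_i-H_i^{-1}\|$ are at most $\eta\epsilon^{-2}$ there. By (S6) and $\mathbb P(\Omega)\ge\eta$, the matrix $\mathbb E[Q\mid\Omega]-\bar Q$ is negligible. Therefore
$$\|\bar Q-\bar G\|\le2\eta\epsilon^{-2}, \tag{S8}$$
and on $\Omega$,
$$|x_i^\top(H_i^{-1}-\bar G)x_i|\le3\eta\epsilon^{-2}\|x_i\|^2+|g_i|. \tag{S9}$$

**Step 2: proof of (ii).** Let
$$t=\zeta^{-1/4}n^{-1/2},\qquad c_i=|g_i|\mathbf 1\{|g_i|>t\},\qquad e_i=t+c_i\ge|g_i| .$$
By (S7),
$$\mathbb E\sum_ic_i^2\le t^{2-m}\sum_i\|g_i\|_m^m\le\zeta^{(m-2)/4}(C\eta^{-3}U)^m ,$$
which is negligible because $m>2$. Lemma S1(i) gives $\mathbb E\sum_{i\ne l}\langle x_i,x_l\rangle^4\le U^2$.

Let $\mathcal E$ be the event on which
$$\sum_ic_i^2\le\eta^7,\qquad\sum_{i\ne l}\langle x_i,x_l\rangle^4\le U^2\eta^{-3},\qquad\Big\|\sum_ix_ix_i^\top\Big\|\le9+3\sqrt n\,\sigma .$$
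By Markov's inequality, each of the first two conditions fails with probability at most $\eta^3$. The third fails with negligible probability, by Theorem 3.1 applied to $x_i/\sqrt6$ with $s=1$ and parameter $1/2$. So $\mathbb P(\mathcal E^c)\le\eta^2$.

On $\mathcal E$, Cauchy–Schwarz gives
$$\Big\|\sum_ic_ix_ix_i^\top\Big\|_F^2=\sum_{i,l}c_ic_l\langle x_i,x_l\rangle^2\le\eta^7\big(9+U\eta^{-3/2}\big)\le\eta^4 .$$
Also $t(9+3\sqrt n\,\sigma)\le12\zeta^{1/4}$ is negligible. Thus the $e_i$ are small.

Since $\|x_i\|^2\le4x_i^\top\bar Gx_i$, inequality (S9) gives the first bound in (ii). On $\Omega$,
$$y_i^\top H_i^{-1}y_i=1-\frac1{1+y_i^\top H^{-1}y_i}\le1-\frac\epsilon4 .$$
Together with (S9), this gives the second bound.

**Step 3: proof of (i).** Let $\bar\beta_i=(1-y_i^\top\bar Qy_i)^{-1}$. For a fixed $y$ with $\|y\|^2\le3$,
$$\Im(y^\top\bar Qy)=\eta\,\mathbb E\|Qy\|^2\ge\eta\,|y^\top\bar Qy|^2/3 .$$
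Distinguishing whether $|y_i^\top\bar Qy_i|\ge1/2$, we obtain $|\bar\beta_i|\le12/\eta$. Hence $|\beta_i-\bar\beta_i|\le48\eta^{-2}|g_i|$.

Take expectations in the identity
$$I=(B-\mathrm i\eta I)Q-\sum_i\beta_iy_iy_i^\top Q_i .$$
Since $Q_i$ is independent of $y_i$,
$$\mathbb E[\beta_iy_iy_i^\top Q_i]=\mathbb E[\bar\beta_iy_iy_i^\top]\bar Q+\mathbb E[(\beta_i-\bar\beta_i)y_iy_i^\top Q_i]+\mathbb E[\bar\beta_iy_iy_i^\top](\mathbb EQ_i-\bar Q).$$
By Cauchy–Schwarz, (S6) and (S7), the sums over $i$ of the last two terms have norms at most $C\eta^{-6}U\sigma$ and $C\eta^{-4}\sigma^2$. Both are negligible.

By (S8), $\|\bar Q^{-1}\|\le5$ and $\|\bar Q^{-1}-\bar G^{-1}\|\le40\eta\epsilon^{-2}$. Multiplying on the right by $\bar Q^{-1}$ and taking real parts gives
$$\Big\|\mathbb EH-\bar G^{-1}-\sum_i\mathbb E\big[\Re(\bar\beta_i-1)\,y_iy_i^\top\big]\Big\|\le50\eta\epsilon^{-2}. \tag{S10}$$

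Put $\bar\delta_i=y_i^\top\bar Gy_i$. If $\bar\delta_i\le1-\epsilon/5$, then (S8) yields
$$|y_i^\top\bar Qy_i-\bar\delta_i|\le8\eta\epsilon^{-2}\bar\delta_i,\qquad|\bar\beta_i|\le10/\epsilon .$$
In this case
$$\Re(\bar\beta_i-1)\ge(1-80\eta\epsilon^{-3})\frac{\bar\delta_i}{1-\bar\delta_i}\ge(1-\epsilon^2)\,h(\bar\delta_i).$$

By (ii), with probability at least $\eta/2$ no index has $\bar\delta_i>1-\epsilon/5$. Since $|\bar\beta_i-1|+h(\bar\delta_i)\le14/\eta$, Lemma S1(iii) shows that the events $\{\bar\delta_i>1-\epsilon/5\}$ contribute negligibly to the expectations.

Write $V$ for the sum in (i). Then (S10) gives
$$\bar G^{-1}+(1-\epsilon^2)V\preceq\mathbb EH+\epsilon^2I .$$
This forces $V\preceq6I$, and hence $\bar G^{-1}+V\preceq\mathbb EH+7\epsilon^2I$. ∎

### S4 Comparison at a fixed level

**Proposition S3.** Assume (S5), and let $k\ge2/\epsilon$. Each of the following implications holds outside an event of probability at most $2\eta$:

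(a) $\Lambda<1\ \Rightarrow\ T\le1+3\epsilon$;

(b) $T\le1\ \Rightarrow\ \Lambda\le1+4\epsilon$;

(c) $\Lambda<1\ \Rightarrow\ \hat T\le1+6\epsilon$;

(d) $\hat T_k<1\ \Rightarrow\ \Lambda\le1+11\epsilon$.

**A deterministic choice of $G$.** For (a) and (c) we may assume that some $G'\succ0$ satisfies $G'^{-1}+\mathcal R(G')\preceq I$, since otherwise $\Lambda\ge1$.

Consider the iteration $G\mapsto(I-\mathcal R(G))^{-1}$ started at $0$. By monotonicity it is well defined, increasing, and bounded by every such $G'$. Its limit $G_*$ is deterministic, satisfies $G_*^{-1}+\mathcal R(G_*)=I$, and lies below every such $G'$.

Put $G=(G_*^{-1}+\epsilon I)^{-1}$ and $\delta_i=x_i^\top Gx_i$. Then
$$\tfrac12I\preceq G\preceq\epsilon^{-1}I,\qquad G^{-1}+\mathcal R(G)\preceq(1+\epsilon)I, \tag{S11}$$
and $\max_i\delta_i\le1-\epsilon$ on the event $\{\Lambda<1\}$.

Let $x_i'=x_i\mathbf 1\{\delta_i\le1-\epsilon\}$, so that $\|x_i'\|^2\le2$. The vectors $G^{1/2}x_i$ are dominated by $G^{1/2}\Gamma G^{1/2}$, as are their multiples by functions of $x_i$ with values in $[0,1]$. For this matrix, $\sigma$ and $U$ grow by factors of at most $\epsilon^{-1}$ and $\epsilon^{-2}$. So the failure probability in Theorem 3.1 is negligible for all these vectors.

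**Proof of (a).** Apply Theorem 3.1 with $s=1$ to $G^{1/2}x_i'$, and conjugate by $G^{-1/2}$. On $\{\Lambda<1\}$, outside a negligible event,
$$\hat\Sigma-\Sigma\preceq\sum_i\big(x_i'x_i'^\top-\mathbb Ex_i'x_i'^\top\big)\preceq(1+\epsilon)\big(G^{-1}+\mathcal R(G)\big)\preceq(1+\epsilon)^2I .$$
Now apply the theorem with $s=-1$ to $G^{1/2}x_i$. Since $\delta/(1+\delta)\le h(\delta)$, it gives the same bound for $\Sigma-\hat\Sigma$. ∎

**Proof of (b).** Let
$$V_i=\sum_{l\ne i}x_i^\top\big(x_lx_l^\top-\mathbb Ex_lx_l^\top\big)x_i .$$
By (S1) and Lemma S1(i), $\|V_i\|_m\le CU/\sqrt n$. Thus $\mathbb P(\max_i|V_i|>1)\le(CU)^mn^{1-m/2}$ is negligible.

If $T\le1$ and $|V_i|\le1$, then, using $\|\Gamma\|\le1$,
$$\|x_i\|^2\ge x_i^\top(\hat\Sigma-\Sigma)x_i\ge\|x_i\|^4-\|x_i\|^2-1 ,$$
so $\|x_i\|^2\le3$. It therefore suffices to work on
$$\Omega=\{T\le1,\ \max_i\|x_i\|^2\le3\},$$
and we may assume that $\mathbb P(\Omega)\ge\eta$.

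Apply Lemma S2 with $f=1$ and $B=(1+\epsilon)I+\Sigma$. It gives $\bar G^{-1}+\mathcal R(\bar G)\preceq(1+2\epsilon)I$, and $\max_ix_i^\top\bar Gx_i\le1$ on $\Omega\cap\mathcal E$. On this event $(1-\epsilon)\bar G$ is admissible in (6). Hence $\Lambda\le(1+2\epsilon)/(1-\epsilon)\le1+4\epsilon$. ∎

**Proof of (c).** Let $f(x)=w(\min(x^\top Gx,1-\epsilon))$ and $f_i=f(x_i')$. By (3),
$$\sum_i\mathbb E\frac{f_i\,x_i'x_i'^\top}{1-f_i\,x_i'^\top Gx_i'}\preceq\mathcal R(G).$$
Apply Theorem 3.1 with $s=1$ to the vectors $f_i^{1/2}G^{1/2}x_i'$. Call the resulting matrix $H_0$ and the resulting event $\mathcal G$. The last display and (S11) give
$$G^{-1/2}H_0G^{-1/2}\preceq(1+\epsilon)^2I-\sum_if_ix_i'x_i'^\top .$$
Consequently the matrix
$$H=(1+4\epsilon)I-\sum_if_ix_i'x_i'^\top$$
satisfies $H\succeq\epsilon I$ on $\mathcal G$, and $\mathbb E[H^{-1}\mathbf 1_{\mathcal G}]\preceq G$.

Apply Lemma S2 to the vectors $x_i'$ with $\Omega=\mathcal G$. Then $\bar G\preceq G/\mathbb P(\mathcal G)\preceq(1+\epsilon^2)G$.

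Work on $\{\Lambda<1\}\cap\mathcal G\cap\mathcal E$, where $x_i'=x_i$. Put $d_i=\delta_i+e_i\in(0,1)$. Part (ii) of the lemma gives
$$x_i^\top H_i^{-1}x_i\le(1+\epsilon^2)^2\delta_i+e_i\le(1+\epsilon/2)\,d_i .$$
Moreover $w(d_j)\le f_j+2e_j$, the $e_j$ are small, and $H_i\preceq2I$. Therefore, for every $i$,
$$(1+6\epsilon)I-\sum_{j\ne i}w(d_j)x_jx_j^\top\succeq H_i+\epsilon I\succeq(1+\epsilon/2)H_i\succeq\frac{x_ix_i^\top}{d_i}.$$
By (2), $\hat T\le1+6\epsilon$. ∎

**Proof of (d).** Let $\Omega=\{\hat T_k<1\}$. We may assume that $\mathbb P(\Omega)\ge2\eta$. Put $J=\lceil1/\epsilon\rceil$, so that $J+1\le k$. On $\Omega$, Algorithm 1 accepts $z=1$. We use its iterates $d^{(j)}$, $H^{(j)}$ and $H_i^{(j)}$, and note that $\|x_i\|^2=d_i^{(1)}<1$.

We compare these iterates with the deterministic sequence
$$G_0=0,\qquad G_{j+1}=\big((1+8\epsilon)I-\mathcal R(G_j)\big)^{-1}.$$

*Claim.* For $0\le j\le J+1$, the matrices $G_0\preceq\dots\preceq G_j$ are well defined, and $G_l\succ0$ for $1\le l\le j$. Moreover, there is an event $\Omega_j\subset\Omega$ with $\mathbb P(\Omega\setminus\Omega_j)\le j\eta^2$ on which
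$$x_i^\top G_jx_i\le(1-2\epsilon)\,d_i^{(j)}+e_i^{(j)}\qquad\text{for all }i, \tag{S12}$$
with small numbers $e_i^{(j)}$.

In particular $\mathbb P(\Omega_j)\ge\eta$. The claim is trivial for $j=0$. Assume it for some $j\le J$, and put
$$f(x)=w\big(\min(x^\top G_jx,1-\epsilon)\big),\qquad H=(1+2\epsilon)I-\sum_if(x_i)x_ix_i^\top .$$
The function $f$ is deterministic, which is what allows Lemma S2 to be used.

On $\Omega_j$, (S12) gives $f(x_i)\le w(d_i^{(j)})+2e_i^{(j)}$. Hence
$$H\succeq H^{(j)}+\epsilon I\succeq\epsilon I,\qquad H_i\succeq H_i^{(j)},\qquad x_i^\top H_i^{-1}x_i\le d_i^{(j+1)} .$$
Apply Lemma S2 with the event $\Omega_j$. Set $\Omega_{j+1}=\Omega_j\cap\mathcal E$ and $G'=(1-3\epsilon)\bar G$. By part (ii), on $\Omega_{j+1}$,
$$x_i^\top G'x_i\le\frac{1-3\epsilon}{1-\epsilon^2}\big(d_i^{(j+1)}+e_i\big)\le(1-2\epsilon)\,d_i^{(j+1)}+e_i. \tag{S13}$$
Write $\psi(x)=f(x)\big(1+h(f(x)\,x^\top\bar Gx)\big)$. By part (i),
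$$G'^{-1}+\sum_i\mathbb E[\psi(x_i)x_ix_i^\top]\preceq\frac{1+3\epsilon}{1-3\epsilon}\,I\preceq(1+8\epsilon)I. \tag{S14}$$

We now show that $G_l\preceq G'$ for all $l\le j+1$. This is clear for $l=0$. Suppose that it holds for some $l\le j$. Fix $x$ and put $a=\min(x^\top G_lx,1-\epsilon)$. Then $f(x)\ge w(a)$ and $x^\top\bar Gx\ge a$. By (3),
$$\psi(x)\ge\frac{w(a)}{1-a\,w(a)}=\frac a{1-a}=h(x^\top G_lx).$$
So (S14) yields $(1+8\epsilon)I-\mathcal R(G_l)\succeq G'^{-1}\succ0$. Thus $G_{l+1}$ is well defined, positive definite and at most $G'$.

Monotonicity of $\mathcal R$ gives $G_{j+1}\succeq G_j$, and (S13) gives (S12) for $j+1$. This proves the claim.

*Averaging.* On $\Omega_{J+1}$ we have
$$x_i^\top G_Jx_i\le x_i^\top G_{J+1}x_i\le1-2\epsilon+\eta\le1-\epsilon\qquad\text{for all }i .$$
Hence $G=J^{-1}\sum_{j=1}^JG_j\preceq G_J$ is admissible in (6) on that event.

The matrix inverse is operator convex, and $h$ is convex on $[0,1-\epsilon]$. By Lemma S1(iii), the set $\{x:x^\top G_Jx>1-\epsilon\}$ contributes negligibly to $\mathcal R(G)$. Therefore
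$$G^{-1}+\mathcal R(G)\preceq\frac1J\sum_{j=1}^J\big(G_j^{-1}+\mathcal R(G_j)\big)+\epsilon I=(1+9\epsilon)I+\frac{\mathcal R(G_J)}J ,$$
where the sum telescopes by the definition of $G_j$. Since $G_{J+1}\succ0$, we have $\mathcal R(G_J)\preceq2I$. Thus $\Lambda\le1+11\epsilon$ on $\Omega_{J+1}$. ∎

### S5 Proof of Theorems 3.2 and 3.3

Let $\epsilon\le\epsilon_0$, $n\ge\epsilon^{-K_0}$ and $k\ge2/\epsilon$. Define
$$z_0=\frac{\|\Sigma\|_F}{\sqrt n}+\frac{\operatorname{tr}\Sigma}n,\qquad\tau_0=\epsilon z_0+\epsilon^{-K_0}\frac{\|\Sigma\|}{\sqrt n}.$$

**Step 1: crude bounds.** By Lemma S1(i) and Chebyshev's inequality,
$$\tfrac12\operatorname{tr}\Sigma\le\operatorname{tr}\hat\Sigma\le2\operatorname{tr}\Sigma$$
with probability at least $1-4L^4/n$. We work on this event. Both $T$ and $\hat T$ are at most $2\operatorname{tr}\Sigma$. Taking $G=I/(4\operatorname{tr}\Sigma)$ in (6) gives $\Lambda\le5\epsilon^{-1}\operatorname{tr}\Sigma$.

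We also claim that
$$\Lambda\ge c\,z_0. \tag{S15}$$
Let $z>\Lambda$, and take an admissible $G$ with $G^{-1}+\mathcal R(G)\preceq zI$. Then $G\succeq I/z$. So $\|x_i\|^2\le z$ for all $i$, and $nz\ge\operatorname{tr}\Sigma/2$.

Let $X$ have the average of the laws of the $X_i$. Pair the inequality $\mathcal R(G)\preceq zI$ with $\Sigma^2$, and use $h(\delta)\ge\min(\delta,1)$. This gives
$$z\|\Sigma\|_F^2\ge\mathbb E\Big[\min\Big(\frac{\|X\|^2}{nz},1\Big)\|\Sigma X\|^2\Big].$$
By the Paley–Zygmund and Markov inequalities, with probability at least $1/(8L^4)$ we have both
$$X^\top\Sigma X\ge\tfrac12\|\Sigma\|_F^2\qquad\text{and}\qquad\|X\|^2\le8L^4\operatorname{tr}\Sigma\le16L^4nz .$$
Since $\|X\|^2\|\Sigma X\|^2\ge(X^\top\Sigma X)^2$, it follows that $z^2\ge\|\Sigma\|_F^2/(512L^8n)$. This proves (S15).

**Step 2: a grid of levels.** Let $\tau_j=(1+\epsilon)^j\tau_0$ for $0\le j\le C\epsilon^{-1}\log n$. Since $\tau_0\ge\epsilon\operatorname{tr}\Sigma/n$, we can choose $C$ so that the last level exceeds $5\epsilon^{-1}\operatorname{tr}\Sigma$.

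The vectors $x_i/\sqrt{\tau_j}$ are dominated by $L^2\Sigma/(n\tau_j)$. For them,
$$U\le L^4\epsilon^{-2},\qquad\sigma\le L^2\epsilon^{K_0}(1+\epsilon)^{-j},$$
so (S5) holds. This rescaling divides each of $T$, $\hat T$, $\hat T_k$ and $\Lambda$ by $\tau_j$.

Apply Proposition S3 at every level. The total exceptional probability is at most
$$8\sum_j\big(L^2\epsilon^{K_0}(1+\epsilon)^{-j}+n^{-1}\big)^b\le C\epsilon^{-1}\big(\epsilon^{bK_0}+n^{-b}\log n\big).$$
For $K_0$ large, this plus $4L^4/n$ is at most $\epsilon$.

**Step 3: conclusion.** For $Y\in\{T,\Lambda,\hat T,\hat T_k\}$, put $\bar Y=\max(Y,\tau_0)$. The first level that exceeds $\bar Y$ is at most $(1+\epsilon)\bar Y$.

Using implications (a)–(d) at these levels, together with (4), we find that the four numbers $\bar Y$ agree up to a factor $1+C\epsilon$. Hence
$$|Y-T|\le C\epsilon T+C\tau_0 .$$

By (S15), $z_0\le C\Lambda\le C(T+\tau_0)$. For small $\epsilon_0$, the term $\epsilon z_0$ in $\tau_0$ can be absorbed on the left, so
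$$z_0\le CT+C\epsilon^{-K_0}\frac{\|\Sigma\|}{\sqrt n}.$$
Substituting this into $\tau_0$ gives
$$|Y-T|\le C\epsilon T+C\epsilon^{-K_0}\frac{\|\Sigma\|}{\sqrt n}.$$
The last two displays, with $Y=\Lambda$, prove Theorem 3.2 for a sufficiently large $K$. Taking $Y=\hat T$ and $Y=\hat T_k$, and replacing $\epsilon$ by $\epsilon/C$, proves Theorem 3.3. ∎

## References

Abdalla, P. and Zhivotovskiy, N. (2022). Covariance estimation: optimal dimension-free guarantees for adversarial corruption and heavy tails. arXiv:2205.08494.

Bai, Z. D. and Yin, Y. Q. (1993). Limit of the smallest eigenvalue of a large dimensional sample covariance matrix. *Ann. Probab.* 21.

Bandeira, A. S., Cipolloni, G., Schröder, D. and van Handel, R. (2024). Matrix concentration inequalities and free probability II. arXiv:2406.11453.

Batson, J., Spielman, D. A. and Srivastava, N. (2012). Twice-Ramanujan sparsifiers. *SIAM J. Comput.* 41.

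Brailovskaya, T. and van Handel, R. (2024). Universality and sharp matrix concentration inequalities. *Geom. Funct. Anal.* 34.

Chafaï, D. and Tikhomirov, K. (2018). On the convergence of the extremal eigenvalues of empirical covariance matrices with dependence. *Probab. Theory Related Fields* 170.

Chen, G. and Lyu, X. (2026). Tracy–Widom law for sample covariance matrices under quadratic form concentration. arXiv:2610.41416.

Dette, H. and Rohde, A. (2024). Computationally tractable nonparametric bootstrap of high-dimensional sample covariance matrices. arXiv:2406.16849.

Ding, X., Hu, Y. and Xie, J. (2026). Bias-corrected multiplier bootstrap inference for spectral edges of large covariance matrices. arXiv:2607.08089.

Dörnemann, N. and Lopes, M. E. (2025). Tracy–Widom, Gaussian, and bootstrap: approximations for leading eigenvalues in high-dimensional PCA. arXiv:2503.23097.

El Karoui, N. and Purdom, E. (2019). The non-parametric bootstrap and spectral analysis in moderate and high-dimension. *AISTATS*.

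Giessing, A. (2023). Gaussian and bootstrap approximations for suprema of empirical processes. Preprint.

Han, F., Xu, S. and Zhou, W.-X. (2018). On Gaussian comparison inequality and its application to spectral analysis of large random matrices. *Bernoulli* 24.

Han, Q. (2022). Exact bounds for some quadratic empirical processes with applications. arXiv:2207.13594.

Koltchinskii, V. and Lounici, K. (2017). Concentration inequalities and moment bounds for sample covariance operators. *Bernoulli* 23.

Lehner, F. (1999). Computing norms of free operators with matrix coefficients. *Amer. J. Math.* 121.

Lopes, M. E., Blandino, A. and Aue, A. (2019). Bootstrapping spectral statistics in high dimensions. *Biometrika* 106.

Lopes, M. E., Erichson, N. B. and Mahoney, M. W. (2023). Bootstrapping the operator norm in high dimensions: error estimation for covariance matrices and sketching. *Bernoulli* 29.

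Ma, R. and Misiakiewicz, T. (2026). The anisotropic local law for sample covariance matrices under quadratic-form concentration. arXiv:2609.09440.

Maronna, R. A. (1976). Robust M-estimators of multivariate location and scatter. *Ann. Statist.* 4.

Martinez-Taboada, D. and Ramdas, A. (2026). Intrinsic-dimension empirical Bernstein inequalities for bounded self-adjoint operators. arXiv:2605.15278.

Mestre, X. (2008). Improved estimation of eigenvalues and eigenvectors of covariance matrices using their sample estimates. *IEEE Trans. Inform. Theory* 54.

Onatski, A., Moreira, M. J. and Hallin, M. (2013). Asymptotic power of sphericity tests for high-dimensional data. *Ann. Statist.* 41.

Silverstein, J. W. and Bai, Z. D. (1995). On the empirical distribution of eigenvalues of a class of large dimensional random matrices. *J. Multivariate Anal.* 54.

Srivastava, N. and Vershynin, R. (2013). Covariance estimation for distributions with $2+\varepsilon$ moments. *Ann. Probab.* 41.

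Stojnic, M. (2026). Precise sample covariance spectral norm error – an RDT view. arXiv:2607.14460.

Tikhomirov, K. (2018). Sample covariance matrices of heavy-tailed distributions. *Int. Math. Res. Not.*

von Soosten, P. and Warzel, S. (2019). Random characteristics for Wigner matrices. *Electron. Commun. Probab.* 24.

Wang, S. and Lopes, M. E. (2022). A bootstrap method for spectral statistics in high-dimensional elliptical models. arXiv:2209.03556.

Zhang, G., Jiang, D. and Yao, F. (2024). Universal bootstrap for spectral statistics: beyond Gaussian approximation. arXiv:2412.20019.
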